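\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{ex}[dfn]{Example}
\newtheorem{qrh}{Zero-Free Half-Plane Theorem}
\renewcommand{\theqrh}{}
\newtheorem{edix}{Edixhoven's Theorem}
\renewcommand{\theedix}{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}{$\diamond$}
\newcommand{\qed}{\hfill$\blacksquare$}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

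\begin{document}
\title{Andr\'e--Oort for Fewnomials via Inert Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an Andr\'e--Oort theorem for $Y(1)^n$ in which the number of monomial
terms replaces the degree. If a variety is cut out by polynomials with at most
$t$ terms each, over a number field of degree $d$, then its maximal special
subvarieties have complexity at most $(td)^{\kappa(n)}$. The bound is effective
and independent of both the exponents and the heights of the coefficients.
For $n=1$ we find the optimal exponent, up to $\eps$. These results use the
recent zero-free half-plane for Dirichlet $L$-functions. Without that input,
we also prove Riffaut's conjecture that no singular modulus of degree at least
$3$ is a root of a rational trinomial. Our main tool is a $p$-adic zero
estimate for sparse polynomials, applied at a prime that is inert in the CM
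field.
\end{abstract}

\section{Introduction and Main Results}

A {\bf singular modulus} is the $j$-invariant of an elliptic curve with complex
multiplication. The Andr\'e--Oort theorem for $Y(1)^n=\C^n$, due to Pila
\cite{pila}, says that the solutions in singular moduli of a polynomial system
lie on finitely many special subvarieties of its zero set. The known general
bounds for these subvarieties grow with the degree of the system. Many natural
equations, however, have few terms and arbitrary exponents. The simplest is
$x^m+Ax^k+B=0$, and Riffaut \cite{riffaut} conjectured that, for rational $A$
and $B$, it has no solution in singular moduli of degree at least $3$. We settle
this conjecture, and we show that in every dimension the number of terms can
take over the role of the degree.

We first fix our terminology. Write $\Delta(x)$ for the discriminant of a
singular modulus $x$, and call $\Q(\sqrt{\Delta(x)})$ its {\bf CM field}. The
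singular moduli of discriminant $\Delta$ are algebraic integers, and they form
one Galois orbit, whose size is the class number $\cl(\Delta)$. Let $\Phi_N$ be
the modular polynomial of level $N$.

\begin{dfn}
A {\bf $t$-nomial} is a polynomial with at most $t$ terms. A {\bf special
point} is a tuple of singular moduli. A {\bf special curve} in $\C^I$ is a set
$\{(j(g_i\tau))_{i\in I}\mid \mathrm{Im}\,\tau>0\}$ with
$g_i\in\mathrm{GL}_2^+(\Q)$. For distinct $i,i'\in I$ it satisfies
$\Phi_N(X_i,X_{i'})=0$ for a unique {\bf level} $N$, namely the determinant of
the primitive integral multiple of $g_{i'}g_i^{-1}$.

A {\bf special subvariety} $S\subseteq\C^n$ is a product of a special point in
$\C^{I_0}$ and special curves in $\C^{I_1},\ldots,\C^{I_r}$, for a partition
$I_0,\ldots,I_r$ of $\{1,\ldots,n\}$ with $I_0$ possibly empty. Its
{\bf complexity} $c(S)$ is the maximum of $1$, the levels of its curves, and
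the numbers $|\Delta(x_i)|$ for its constant coordinates $x_i$. \dia
\end{dfn}

\subsection{Special Subvarieties of Sparse Varieties}

\begin{thm}
\label{thm:big}
For every $n$ there is an effectively computable $\kappa=\kappa(n)$ with the
following property. Let $t\geq2$, let $L\subset\C$ be a number field of degree
$d$, and let $V\subseteq\C^n$ be the common zero set of any family of
$t$-nomials in $L[X_1,\ldots,X_n]$. Then every maximal special subvariety $S$
of $V$ satisfies $c(S)\leq(td)^{\kappa}$.
\end{thm}

Only finitely many special subvarieties have complexity below a given bound.
So one finite list, depending only on $(n,t,d)$, serves for all such $V$.

\begin{ex}
Consider all the surfaces
\[ a_1X_1^{m_1}+a_2X_2^{m_2}+a_3X_3^{m_3}=b \]
with rational coefficients and arbitrary positive exponents. Their isolated
special points (those lying on no positive-dimensional special subvariety of
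the surface) all have discriminants bounded by $4^{\kappa(3)}$. Pila's theorem
gives a separate bound for each value of $\max m_i$. \dia
\end{ex}

\begin{ex}
Every nonzero multiple of $\Phi_N$ in $\C[X,Y]$ has at least $N^{1/\kappa(2)}$
terms. Indeed, the multiples supported in a given finite set form a vector
space defined over $\Q$, and $\{\Phi_N=0\}$ is a maximal special subvariety of
any curve containing it. \dia
\end{ex}

In one variable we get a nearly sharp bound, even for complex coefficients.

\begin{thm}
\label{thm:one}
Let $\eps>0$. Then, with effective implied constants:
\begin{enumerate}
\item A nonzero $t$-nomial in $\C[X]$ vanishes at $O_\eps(t|\Delta|^\eps)$
singular moduli of discriminant $\Delta$.
\item If a singular modulus $x$ is a root of a nonzero $t$-nomial over a number
field of degree $d$, then $|\Delta(x)|=O_\eps((td)^{2+\eps})$.
\end{enumerate}
\end{thm}

The exponent $2$ cannot be lowered in either $t$ or $d$. To see this, take the
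minimal polynomial of $x$, or the binomial $X-x$, and recall that
$\cl(\Delta)=O_\eps(|\Delta|^{1/2+\eps})$. For rational trinomials we have an
exact answer.

\begin{thm}[Riffaut's Conjecture]
\label{thm:rif}
No singular modulus of degree at least $3$ is a root of a nonzero trinomial in
$\Q[X]$.
\end{thm}

Theorems \ref{thm:big} and \ref{thm:one} rely on the zero-free half-plane for
Dirichlet $L$-functions established in the 2026 preprint \cite{openai}, which
we state in Section \ref{sub:cm}. It enters only through Lemma \ref{lemma:cm},
and any fixed half-plane would suffice. Theorem \ref{thm:rif} does not use it.

All three proofs start from the same fact: if $p$ is inert in the CM field and
prime to the discriminant, then the whole Galois orbit of a singular modulus
lies in one quadratic extension of $\Q_p$. On a $p$-adic disc, a $t$-nomial
behaves like a polynomial of degree $O(t)$, whatever its exponents. In one
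variable this bounds the size of the orbit. In several variables, Wronskians
and an interpolation determinant place the orbit on a variety of low degree,
whose component through our point lies {\bf inside} $V$. A split prime then
shows that this component is special.

\subsection{Related Work}

Andr\'e \cite{andre} proved the Andr\'e--Oort conjecture for $\C^2$, and
Edixhoven \cite{edix} proved it for $\C^n$ under GRH. Pila's unconditional
proof gives a bound depending only on $n$, $d$, and the degree of $V$
\cite[Thm.\ 13.2]{pila}. Effective results include those for curves
\cite{kuhne,bmz}, for linear varieties \cite{bk}, and for general varieties
away from one exceptional CM field \cite{bin19}. Binyamini \cite{bin22} also
obtained bounds polynomial in the degree and the height.

Uniformity in the exponents was known for equations of particular shapes.
Pila and Tsimerman \cite{pt} treated multiplicative relations among singular
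moduli (see also \cite{bgt}). Riffaut \cite{riffaut} and Luca and Riffaut
\cite{lr} treated $Ax^m+By^k=C$ over $\Q$ for $x\neq y$. The closest work in
arbitrary dimension is Fowler's \cite{fowler}, on
$a_1X_1^m+\cdots+a_nX_n^m=b$. He gives one explicit bound that is independent
of the height of the coefficients but depends on $m$, and another that is
independent of $m$ but depends on the height. Theorem \ref{thm:big} removes
both dependences and allows arbitrary monomials, although we do not compute
$\kappa(n)$. We know of no earlier bound for general $t$-nomials that is
independent of the degree, even an ineffective one or one assuming GRH.

Bilu, Luca, and Pizarro-Madariaga \cite{blp} proved Riffaut's conjecture under
GRH, and showed unconditionally that a counterexample has no small split prime.
Our proof of Theorem \ref{thm:rif} rests on their work. It adds the observation
that a small inert prime is also impossible, by Lenstra's $p$-adic analogue of
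Descartes' Rule \cite{lenstra}.

Several of our techniques are borrowed. The determinant method is due to
Bombieri and Pila \cite{bp}, and its $p$-adic form, with an auxiliary prime
found by averaging, to Heath-Brown \cite{hb}. Bombieri and Zannier \cite{bz}
used all the places above $p$ at once to study totally $p$-adic numbers.
Wronskians were used to count zeros in \cite{vp,kpt}, and to bound solutions of
$p$-adic differential equations in \cite{dr}. The use of split primes is
Edixhoven's \cite{edix}, and Assertion (3) of Lemma \ref{lemma:cm} is a variant
of known results on intersections of class fields \cite{kuhne21}. The new
ingredient is Theorem \ref{thm:zero}.

\section{Background and Ancillary Results}

We collect here the tools used in Section \ref{sec:proofs}. Results quoted from
the literature carry a reference, and the rest are proved in the Appendix.
For $B\geq2$, we write $\poly(B)$ for a quantity at most $B^{k}$, where $k$ is
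effective and depends only on $n$.

\subsection{Heights and $p$-adic Roots}

For each prime $p$, fix an embedding $\Qb\subset\C_p$, and let $v_p$ be the
valuation with $v_p(p)=1$. Let $\cO_p$ be the ring of integers of the
unramified quadratic extension of $\Q_p$.

The {\bf height} $h(\alpha)$ of an algebraic integer is the average of
$\log\max\{1,|\alpha'|\}$ over its complex conjugates $\alpha'$. For a point
$x$ we put $h(x):=\sum_ih(x_i)$. If $\alpha\neq0$ is an algebraic integer in a
Galois number field with group $G$, then factoring its norm gives
\begin{equation}
\label{eq:norm}
\sum_p\log p\cdot\frac1{\#G}\sum_{\sigma\in G}v_p(\sigma\alpha)\leq h(\alpha).
\end{equation}
We write $\Orb_E(x)$ for the set of conjugates of $x$ over a number field $E$.

\begin{dfn}
Let the coordinates of $x\in\Qb^n$ be nonzero algebraic integers. A prime
$p\geq5$ is {\bf admissible} for $x$ if $\Orb_\Q(x)\subset\cO_p^n$. We call $x$
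{\bf $B$-small} if $h(x)\leq B$ and
\[ \sum_{p\leq T,\ p\text{ admissible}}\log p\;\geq\;T/4
\qquad\text{for all }T\geq B. \quad\diamond \]
\end{dfn}

\begin{lemma}
\label{lemma:prime}
Let $x$ be $B$-small, and let $\alpha\neq0$ be an algebraic integer in the
field generated by $\Orb_\Q(x)$, with $h(\alpha)\leq B$. Then there is an
admissible $p\leq9B$ such that at least half of the conjugates of $\alpha$ are
$p$-adic units.
\end{lemma}

The next lemma is a form of Lenstra's rule \cite{lenstra}. We include a proof
to justify the constants.

\begin{lemma}
\label{lemma:lenstra}
Let $f\in\C_p[X]$ be a nonzero $t$-nomial, and let $y\in\C_p^*$.
\begin{enumerate}
\item If $p\geq5$, then $f$ has at most $2t$ roots $z$ with $v_p(z/y-1)\geq1$.
\item If $p=2$ and $t=3$, then $f$ has at most $2$ roots $z$ with
$v_2(z/y-1)\geq2$.
\end{enumerate}
\end{lemma}

\subsection{Arithmetic of Singular Moduli}
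\label{sub:cm}

Suppose all coordinates of a special point $x$ have CM field $K$. Let $M(x)$ be
the ring class field of $K$ whose conductor is the least common multiple of
their conductors. It contains the coordinates of $x$ and is Galois over $\Q$.
We use the following classical facts \cite[\S\S9, 11]{cox}, \cite[\S5]{edix},
in which $p$ and $\ell$ are primes dividing no $\Delta(x_i)$.
\begin{itemize}
\item[(F1)] If $p$ is inert in $K$, then the ideal $(p)$ splits completely in
$M(x)/K$. Hence $\Orb_\Q(x)\subset\cO_p^n$.
\item[(F2)] If $\ell$ splits in $K$, then a Frobenius element at $\ell$ maps
$x$ to a point $x'$ with $\Phi_\ell(x_i,x_i')=0$ for all $i$.
\item[(F3)] $\Gal(M(x)/K)$ is the class group of the corresponding order, and
every other element of $\Gal(M(x)/\Q)$ acts on it by inversion.
\end{itemize}

\begin{qrh}
{\rm \cite[Thm.\ 1.1]{openai} (see also \cite{liu})}
No Dirichlet $L$-function has a zero with real part greater than $7/8$. \qed
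\end{qrh}

\begin{lemma}
\label{lemma:cm}
For each $\eps>0$ there is an effective $C=C(n,\eps)\geq4$ with the following
properties. Below, all special points have at most $n$ coordinates, each with
$|\Delta|\leq D$.
\begin{enumerate}
\item $\cl(\Delta)\geq|\Delta|^{1/2-\eps}/C$ for every discriminant $\Delta<0$.
\item Suppose the coordinates of $x$ are nonzero and have the same CM field
$K$, and let $B\geq CD^\eps$. Then $x$ is $B$-small, and some prime
$\ell\in(B,12B]$ splits in $K$ and divides no $\Delta(x_i)$.
\item Let $x^{(1)},\ldots,x^{(k)}$, with $k\leq n$, be special points having
one CM field each, these fields being distinct. Put $M_i:=M(x^{(i)})$, and let
$L$ have degree $d$. Then $E_i:=M_i\cap\big(L\prod_{i'\neq i}M_{i'}\big)$ has
degree at most $CdD^\eps$.
\end{enumerate}
\end{lemma}

We also need the known restrictions on a counterexample to Riffaut's
conjecture.

\begin{thm}
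\label{thm:known}
{\rm (1) \cite[Thms.\ 1.3, 1.4, Cor.\ 5.2]{blp}} Suppose $\cl(\Delta)\geq3$,
and the singular moduli of discriminant $\Delta$ are roots of
$X^m+AX^k+B\in\Q[X]$, where $m>k>0$ and $B\neq0$. Then $\Delta$ is odd and
fundamental, $|\Delta|>10^{11}$, and every prime that splits in
$\Q(\sqrt\Delta)$ exceeds $4|\Delta|^{1/2}/\log|\Delta|$.

\noindent
{\rm (2) \cite{watkins}} Every fundamental $\Delta<0$ with
$\cl(\Delta)\leq100$ satisfies $|\Delta|<2.4\cdot10^6$. \qed
\end{thm}

\subsection{A Zero Estimate for Fewnomials}

\begin{dfn}
A {\bf $\Q$-variety} is a closed subvariety $W\subseteq\C^n$ that is defined
and irreducible over $\Q$. Its {\bf components} are its irreducible components
over $\C$, and $\deg W$ is the sum of their degrees. An algebraic point
$x\in W$ is {\bf $m$-generic} on $W$ if every polynomial over $\Q$ of degree at
most $m$ that vanishes at $x$ vanishes on $W$. \dia
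\end{dfn}

For small points, genericity with respect to polynomials of low degree implies
genericity with respect to polynomials with few terms.

\begin{thm}
\label{thm:zero}
There is an effective $\kappa_1=\kappa_1(n)$ with the following property. Let
$B\geq2$ be an integer, and let $x$ be a $B$-small point that is
$B^{\kappa_1}$-generic on a $\Q$-variety $W$ with $\deg W\leq B$. Then $x$ lies
on a unique component $W_x$ of $W$. Moreover, if a $B$-nomial
$F\in\C[X_1,\ldots,X_n]$ vanishes on $\Orb_E(x)$ for some $E$ with
$[E:\Q]\leq B$, then $F$ vanishes on $W_x$.
\end{thm}

\subsection{Hecke Correspondences}

For a prime $\ell$ and a variety $W\subseteq\C^n$, let $T_\ell W$ be the set of
$y'\in\C^n$ for which some $y\in W$ satisfies $\Phi_\ell(y_i,y_i')=0$ for all
$i$.

\begin{edix}
{\rm \cite[Thm.\ 4.1]{edix}}
Suppose all components of $W\subseteq\C^n$ have dimension $r$ and contain a
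special point. Let $\ell>3$ be a prime greater than the degrees of the
projections from these components to the coordinate subspaces $\C^r$. If
$W\subseteq T_\ell W$, then every component of $W$ is special. \qed
\end{edix}

\begin{lemma}
\label{lemma:hecke}
There is an effective $\kappa_2=\kappa_2(n)$ with the following property. Let
$x$, $D$, and $B$ be as in Assertion (2) of Lemma \ref{lemma:cm}. If $x$ is
$B^{\kappa_2}$-generic on a $\Q$-variety $W$ with $\deg W\leq B$, then every
component of $W$ is special, of complexity $\poly(B)$.
\end{lemma}

\section{The Proofs of Our Main Results}
\label{sec:proofs}

We begin with the two univariate theorems, whose proofs are short.

\subsection{Proving Theorem \ref{thm:rif}}

Suppose there is a counterexample, of discriminant $\Delta$. After dividing by
a monomial, we are in the situation of Assertion (1) of Theorem
\ref{thm:known}. So $\Delta$ is odd and $2$ does not split, which means that
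$2$ is inert. By (F1), our trinomial has $\cl(\Delta)$ distinct nonzero roots
in $\cO_2$.

Its $2$-adic Newton polygon has at most two edges, so these roots have at most
two valuations. The elements of $\cO_2$ with a given valuation fall into
$\#(\cO_2/4\cO_2)^*=12$ cosets of the group $1+4\cO_2$. Each coset contains at
most two roots, by Assertion (2) of Lemma \ref{lemma:lenstra}. Thus
$\cl(\Delta)\leq2\cdot12\cdot2=48$. Since $\Delta$ is fundamental and
$|\Delta|>10^{11}$, this contradicts Assertion (2) of Theorem \ref{thm:known}.
\qed

\subsection{Proving Theorem \ref{thm:one}}

\noindent{\bf Assertion (1):}
We may assume $\Delta\neq-3$, so that the singular moduli in question are
nonzero. Let $Y$ be the set of those that are roots of our $t$-nomial $f$.
Vanishing on $Y$ is a linear condition on the coefficients, defined over $\Qb$,
so we may assume $f\in\Qb[X]$.

Lemmata \ref{lemma:cm} and \ref{lemma:prime} give an admissible prime
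$p=O_\eps(|\Delta|^{\eps/2})$ at which at least half of the singular moduli of
discriminant $\Delta$ are units. By averaging, there is a Galois automorphism
$\sigma$ such that at least half of $\sigma Y$ lies in $\cO_p^*$. These units
are roots of $\sigma f$, and they lie in fewer than $p^2$ residue classes.
Assertion (1) of Lemma \ref{lemma:lenstra} now gives
$\#Y\leq4tp^2=O_\eps(t|\Delta|^\eps)$. \qed

\step{Assertion (2):}
The $t$-nomial vanishes at no fewer than $\cl(\Delta(x))/d$ conjugates of $x$.
Combine Assertion (1) above with Assertion (1) of Lemma \ref{lemma:cm}. \qed

\subsection{Proving Theorem \ref{thm:big}}

We first prove the following statement, and then remove its dependence on $D$.
\begin{itemize}
\item[($\star$)] There is an effective $\kappa_3=\kappa_3(n)$ such that, for
every $\eps>0$, every special point $x\in V$ with $\max_i|\Delta(x_i)|\leq D$
lies on a special subvariety $S\subseteq V$ with
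$c(S)=O_{n,\eps}\big((tdD^\eps)^{\kappa_3}\big)$.
\end{itemize}

\step{Proving ($\star$):}
If $x_i=0$, we let $X_i=0$ be a constant coordinate of $S$ and make this
substitution in the equations of $V$. No new terms appear. So we may assume
that all $x_i$ are nonzero. Group the coordinates by CM field, writing
$x=(x^{(1)},\ldots,x^{(k)})$. Put $B_0:=\lceil CtdD^\eps\rceil$, with $C$ from
Lemma \ref{lemma:cm}. Let $\kappa'$ be the maximum of $\kappa_1$ and $\kappa_2$
over all dimensions up to $n$.

For each $i$, we construct a $\Q$-variety $W$ on which $x^{(i)}$ is
$(B_0\deg W)^{\kappa'}$-generic. Start with the whole affine space. If
genericity fails, intersect $W$ with a hypersurface witnessing the failure, and
replace $W$ by a $\Q$-irreducible piece containing $x^{(i)}$. This lowers
$\dim W$ and, by B\'ezout's Theorem, multiplies $\deg W$ by at most
$(B_0\deg W)^{\kappa'}$. Genericity is automatic in dimension $0$. So we stop
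after at most $n$ steps, with $B:=B_0\deg W=\poly(B_0)$.

Let $S_i$ be the component of $W$ through $x^{(i)}$. By Lemma
\ref{lemma:hecke}, it is special of complexity $\poly(B_0)$. By Lemma
\ref{lemma:cm} and Theorem \ref{thm:zero}, every complex $t$-nomial that
vanishes on $Y_i:=\Orb_{E_i}(x^{(i)})$ vanishes on $S_i$.

Now let $F$ be one of the defining $t$-nomials of $V$. Every element of
$\Gal(M_i/E_i)$ extends to an automorphism of $\Qb$ fixing $L$ and all the
other $M_{i'}$. Hence $F$ vanishes on $Y_1\times\cdots\times Y_k$. If we assign
complex values to the variables outside one group, what remains of $F$ is still
a $t$-nomial. We can therefore replace the factors $Y_i$ by $S_i$, one at a
time. Thus $S:=S_1\times\cdots\times S_k$ lies in $V$, which proves ($\star$).

\step{Removing the dependence on $D$:}
Let $S^*$ be a maximal special subvariety of $V$, with partition
$I_0,\ldots,I_r$ and complexity $c$. By Bertrand's Postulate there are distinct
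primes $q_1,\ldots,q_r$ in $(4c^2,2^{n+2}c^2]$. Let $x\in S^*$ be a point
having, for each $k\geq1$, one coordinate in $I_k$ equal to $j(\sqrt{-q_k})$.
All coordinates of $x$ in $I_k$ then have CM field $\Q(\sqrt{-q_k})$ and satisfy
\[ 4c^2<|\Delta(x_i)|\leq4q_kc^2\leq 2^{n+4}c^4. \]
The coordinates in $I_0$ satisfy $|\Delta(x_i)|\leq c$. In particular,
coordinates in different parts of the partition have different CM fields.

Apply ($\star$) with $D=2^{n+4}c^4$ and $\eps=1/(8\kappa_3)$. We get a special
$S$ with $x\in S\subseteq V$ and $c(S)=O_n((td)^{\kappa_3}c^{1/2})$. If
$c(S)\geq c$, then $c=O_n((td)^{2\kappa_3})$, and we are done because $t\geq2$.
So suppose $c(S)<c$. We will show that $S^*\subseteq S$. Maximality then gives
$S^*=S$, a contradiction.

The constant coordinates of $S$ have $|\Delta|<c$, so they belong to $I_0$ and
are constant on $S^*$ too. Now let $Z\subseteq\C^I$ be one of the curves of
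$S$. We must show that the projection $Z^*$ of $S^*$ to $\C^I$ lies in $Z$. The
$x_i$ with $i\in I$ share a CM field, so $I$ lies in a single $I_k$. If $k=0$,
then $Z^*$ is the point $(x_i)_{i\in I}\in Z$.

If $k\geq1$, then $Z$ and $Z^*$ are special curves through $(x_i)_{i\in I}$,
with levels at most $c$. Fix $i_0\in I$, and fix $\tau_0$ with
$j(\tau_0)=x_{i_0}$. We can parametrize the two curves as $(j(g_i\tau))_i$ and
$(j(g_i^*\tau))_i$, where $g_{i_0}=g_{i_0}^*=1$, all the matrices are integral
of determinant at most $c$, and $\tau_0$ maps to $(x_i)_{i\in I}$ in both
cases. After multiplying each $g_i^*$ on the left by an element of
$\mathrm{SL}_2(\Z)$, we have $g_i\tau_0=g_i^*\tau_0$.

The integral matrix $\mathrm{adj}(g_i)g_i^*$ then fixes $\tau_0$ and has
determinant at most $c^2$. If it were not scalar, $\tau_0$ would be a root of
an integral quadratic with discriminant in $[-4c^2,0)$. That is impossible,
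since $|\Delta(x_{i_0})|>4c^2$. So the matrix is scalar for every $i$, and
$Z^*=Z$. \qed

\appendix
\section{Appendix: Postponed Proofs}

\subsection{The Lemmata}

\noindent{\bf Proof of Lemma \ref{lemma:prime}:}
At an admissible prime, every conjugate of $\alpha$ lies in $\cO_p$, so the
non-units among them have valuation at least $1$. If the lemma failed, then
(\ref{eq:norm}) would give $B\geq h(\alpha)\geq\frac12\cdot\frac{9B}4$. \qed

\step{Proof of Lemma \ref{lemma:lenstra}:}
Write $g(u):=f(y(1+u))=\sum_{i=1}^tb_i(1+u)^{\lambda_i}=\sum_kg_ku^k$. Then
$k!\,g_k=\sum_ib_i(\lambda_i)_k$, where $(Z)_k:=Z(Z-1)\cdots(Z-k+1)$. The
polynomials $(Z)_0,\ldots,(Z)_{t-1}$ form a $\Z$-basis of
$\Z[Z]/\prod_i(Z-\lambda_i)$. So every $k!\,g_k$ is an integral combination of
the first $t$ of these numbers. After scaling $f$, we thus have
$v_p(g_k)\geq-v_p(k!)$ for all $k$, with equality for some $k<t$.

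By the Newton polygon, the number of roots of $g$ with $v_p(u)\geq a$ is the
largest $k$ minimizing $v_p(g_k)+ak$. If $p\geq5$ and $a=1$, the minimum is at
most $t-1$, while $v_p(g_k)+k\geq3k/4$. This gives Assertion (1). If $p=2$,
$t=3$, and $a=2$, the minimum is at most $\max\{0,2,3\}=3$, while
$v_2(g_k)+2k\geq k+1\geq4$ for $k\geq3$. This gives Assertion (2). \qed

\step{Proof of Lemma \ref{lemma:cm}:}
All implied constants below are effective. Let $\chi$ be the character of an
imaginary quadratic field $K$, and let $q$ be its conductor.

\step{Assertion (1):}
Since $L(s,\chi)$ has no exceptional zero, we have $L(1,\chi)\gg1/\log q$
\cite[Thm.\ 11.4]{mv}. Now apply the class number formula, together with its
extension to orders \cite[Thm.\ 7.24]{cox}.

\step{Assertion (2):}
The singular moduli of discriminant $\Delta$ correspond to the reduced
primitive forms $(a,b,c)$ with $b^2-4ac=\Delta$. The one attached to $(a,b,c)$
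has absolute value at most $e^{\pi|\Delta|^{1/2}/a}+2079$
\cite[Lemma 1]{bmz}. We have $|b|\leq a\leq|\Delta|^{1/2}$, and $a$ divides
$b^2-\Delta$. Summing first over $a$ and using the divisor bound, we find
\[ \sum_{(a,b,c)}\frac1a\;\ll_\eps\;|\Delta|^{\eps/4}
\sum_{|b|\leq|\Delta|^{1/2}}\frac1{\max\{1,|b|\}}\;\ll_\eps\;|\Delta|^{\eps/2}. \]
Together with Assertion (1), this yields $h(x)\ll_{n,\eps}D^\eps$.

Next, the zero-free half-plane and the explicit formula \cite[Ch.\ 12]{mv} give
\[ \sum_{p\leq T}\chi(p)\log p\ll T^{7/8}\log^2(qT). \]
The primes dividing $6\prod_i\Delta(x_i)$ contribute $O(n\log D)$ to
$\sum\log p$. Discard them. For $T\geq CD^\eps$, the Prime Number Theorem then
shows that $\sum_{p\leq T}\log p\geq T/4$, both over the remaining inert primes
and over the remaining split primes. The former are admissible by (F1), so $x$
is $B$-small. For the latter, take $T=12B$ and use
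$\sum_{p\leq B}\log p<2B$.

\step{Assertion (3):}
Put $M':=\prod_{i'\neq i}M_{i'}$. Since $M_i$ is Galois over $\Q$, we have
$[E_i:\Q]\leq d\,[M_i\cap M':\Q]$. Let $K_1,\ldots,K_k$ be the CM fields, with
characters $\chi_1,\ldots,\chi_k$, and put $\Cl_i:=\Gal(M_i/K_i)$. The group
$A:=\Gal(M_1\cdots M_k/K_1\cdots K_k)$ embeds in
$\Cl_1\times\cdots\times\Cl_k$. Its projection $A_i$ has index at most
$2^{k-1}$ in $\Cl_i$.

For each $i'\neq i$, choose $\sigma\in\Gal(M_1\cdots M_k/\Q)$ with
$\chi_i(\sigma)\neq\chi_{i'}(\sigma)$. By (F3), the endomorphism
$a\mapsto\sigma a\sigma^{-1}a^{-\chi_{i'}(\sigma)}$ of $A$ raises each
coordinate to some power. The power is $0$ for coordinate $i'$ and $\pm2$ for
coordinate $i$. Composing these $k-1$ maps shows that $\Gal(M_i/M_i\cap M')$
contains all $2^{k-1}$-th powers of elements of $A_i$. Hence
\[ [M_i\cap M':\Q]\leq2^k\,(\#\Cl_i[2])^{k-1}. \]
The order attached to $\Cl_i$ has discriminant at most $D^n$ in absolute value.
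By genus theory, $\#\Cl_i[2]\leq2^s$, where $s$ is the number of primes
dividing that discriminant \cite[Prop.\ 3.11]{cox}. The divisor bound finishes
the proof. \qed

\step{Proof of Lemma \ref{lemma:hecke}:}
Take $\ell\in(B,12B]$ from Lemma \ref{lemma:cm}. By (F2), $x\in T_\ell W$. The
set $T_\ell W$ is the image, under a finite coordinate projection, of the
intersection of $W\times\C^n$ with $n$ hypersurfaces of degree $2\ell$. So it
is closed and defined over $\Q$, and the degrees of its components sum to at
most $(2\ell)^n\deg W=\poly(B)$. It is therefore cut out by polynomials over
$\Q$ of degree $\poly(B)$ \cite{heintz}. For suitable $\kappa_2$, genericity
gives $W\subseteq T_\ell W$.

Every component of $W$ contains a conjugate of $x$, and the degrees of its
projections are at most $\deg W<\ell$. By Edixhoven's Theorem, every component
is special. If $N$ is a level of a component, then that component projects onto
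the curve $\Phi_N=0$, whose degree is at least $N$. So $N\leq B$. If a
component has a constant coordinate of discriminant $\Delta$, then each of its
$\cl(\Delta)$ conjugates is the value of that coordinate on some component. So
$\cl(\Delta)\leq B$, and $|\Delta|=\poly(B)$ by Assertion (1) of Lemma
\ref{lemma:cm} with $\eps=1/6$. \qed

\subsection{The Zero Estimate}

\noindent{\bf Proof of Theorem \ref{thm:zero}:}
Let $r:=\dim W$ and $O:=\Orb_\Q(x)$. The case $r=0$ is trivial, so assume
$r\geq1$. We will invoke genericity only for polynomials of degree $\poly(B)$,
and this determines $\kappa_1$.

We repeatedly use two remarks. First, the polynomials with a given support that
vanish on $\Orb_E(x)$ form a vector space defined over $E$. Second, consider an
$M\times M$ matrix in which each row consists of monomials, of degree at most
$m$ in each variable, evaluated at one point of $O$. Expanding the determinant
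shows that it has height at most
\begin{equation}
\label{eq:det}
M\log M+Mm\,h(x).
\end{equation}

\step{Step 1: Coordinates on $W$.}
Reorder the variables so that $X_1,\ldots,X_r$ is a transcendence basis of the
function field $\Q(W)$. For $i>r$, let $Q_i\in\Z[X_1,\ldots,X_r,X_i]$ be the
primitive irreducible polynomial that vanishes on $W$. Its degree is at most
$B$.

By genericity, $Q_i$ spans the space of polynomials in these variables, of
degree at most $\deg Q_i$, that vanish on $O$. By Cramer's Rule, its
coefficient vector is proportional to a vector of minors of the kind just
described, of size $\poly(B)$. The coefficients of $Q_i$ are coprime, so this
vector of minors is the coefficient vector times a nonzero algebraic integer,
whose norm is at least $1$ in absolute value. Averaging over complex
embeddings, as in (\ref{eq:det}), shows that the coefficients of $Q_i$ have
absolute value at most $\exp(\poly(B))$.

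Put
\[ J:=X_1\cdots X_n\prod_{i>r}\frac{\partial Q_i}{\partial X_i}. \]
Then $\deg J\leq nB$ and $h(J(x))=\poly(B)$. No factor of $J$ vanishes on $W$,
so genericity gives $J(y)\neq0$ for all $y\in O$. The set
$\{Q_{r+1}=\cdots=Q_n=0\}$ is thus smooth of dimension $r$ at $y$, and
coincides with $W$ near $y$. In particular, $y$ lies on a unique component
$W_y$.

Now suppose, for a contradiction, that $F$ vanishes on $Y:=\Orb_E(x)$ but not
on $W_x$. By our first remark we may assume that $F$ has coefficients in $E$.
Then $F$ does not vanish identically on $W_y$ for any $y\in Y$.

\step{Step 2: Differential equations.}
For $k\leq r$, let $\partial_k$ be the derivation of $\Q(W)$ extending
$\partial/\partial X_k$ on $\Q(X_1,\ldots,X_r)$. Implicit differentiation gives
$J\partial_kX_i=X_iA_{ki}$, with $A_{ki}\in\Z[X]$ of degree at most $nB$.
Therefore, for any monomial $f$ and any $a\geq0$, the function
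$(J\partial_k)^af$ is $f$ times an integral polynomial of degree at most $anB$.
This bound does not involve the exponents of $f$.

Write $\Wr_k(f_1,\ldots,f_s):=\det(\partial_k^{a-1}f_b)_{a,b}$. Replacing
$\partial_k$ by $J\partial_k$ multiplies this determinant by $J^{s(s-1)/2}$.
So for monomials $f_1,\ldots,f_s$ with $s\leq B$, we have
\begin{equation}
\label{eq:wr}
\Wr_k(f_1,\ldots,f_s)=J^{-s(s-1)/2}f_1\cdots f_s\cdot
\big(\text{an element of $\Z[X]$ of degree}\leq nB^3\big).
\end{equation}

For each $k$, choose among the monomials of $F$ a maximal list
$f_1,\ldots,f_{s_k}$ that is linearly independent over the subfield
$\ker\partial_k$ of $\Q(W)$. Then $w_{k,s}:=\Wr_k(f_1,\ldots,f_s)$ is nonzero
for $1\leq s\leq s_k$. Put $w_{k,0}:=1$ and $g_{k,s}:=w_{k,s}/w_{k,s-1}$, and
define
\[ \cL_k:=\Big(\partial_k-\frac{\partial_kg_{k,s_k}}{g_{k,s_k}}\Big)\cdots
\Big(\partial_k-\frac{\partial_kg_{k,1}}{g_{k,1}}\Big). \]
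By induction on $s$, the product of the rightmost $s$ factors is the operator
$f\mapsto\Wr_k(f_1,\ldots,f_s,f)/w_{k,s}$, since both are monic of order $s$
and annihilate $f_1,\ldots,f_s$. By maximality, $\cL_k$ annihilates every
monomial of $F$.

Let $P\in\Z[X]$ be the product of the polynomials supplied by (\ref{eq:wr}) for
all the $w_{k,s}$. It does not vanish on $W$, and its degree is at most
$m_1:=n^2B^4$. We have no control over the size of its coefficients.

\step{Step 3: Choosing the prime.}
Choose monomials $\mu_1,\ldots,\mu_{M_1}$ of degree at most $m_1$ that form a
basis for the restrictions to $W$ of the polynomials over $\Q$ of degree at
most $m_1$. Here $M_1=\poly(B)$. On $W$, the polynomial $P$ is a nonzero
rational multiple of some $\widetilde P=\sum_ac_a\mu_a$, where the $c_a$ are
coprime integers.

By genericity and our first remark, the $\mu_a$ are linearly independent over
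$\Qb$ as functions on $O$. So there are $z_1,\ldots,z_{M_1}\in O$ with
\[ \Theta:=\det(\mu_a(z_b))\prod_bJ(z_b)\neq0. \]
By (\ref{eq:det}) we have $h(\Theta)=\poly(B)$. Lemma \ref{lemma:prime}, with
$B$ enlarged accordingly, gives an admissible prime $p=\poly(B)$ at which at
least half of the conjugates of $\Theta$ are units. Write $v:=v_p$, and let $G$
be the group of a Galois number field containing $E$ and the coordinates of
$x$.

Call $y\in O$ {\bf good} if $J(y)\widetilde P(y)$ is a $p$-adic unit. If
$\sigma\Theta$ is a unit, then the matrix $(\mu_a(\sigma z_b))$ is invertible
modulo $p$, and all $J(\sigma z_b)$ are units. Since $(c_a)$ is nonzero modulo
$p$, some $\sigma z_b$ is good. As $\sigma$ ranges over $G$, each $\sigma z_b$
is uniformly distributed on $O$. So the proportion of good points in $O$ is at
least $1/(2M_1)$.

\step{Step 4: Expansions on a residue class.}
Fix $\sigma\in G$. Let $U$ be a non-empty set of good points of $\sigma Y$, all
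congruent modulo $p$. Fix $y^0\in U$, and put
$u(y):=(y_k-y_k^0)_{k\leq r}\in(p\cO_p)^r$ for $y\in U$. For multi-indices,
$|\alpha|$ denotes the sum of the entries, and $\alpha\geq\gamma$ is meant
coordinatewise. We prove the following.
\begin{itemize}
\item[($\star\star$)] There is a multi-index $\gamma$ with $|\gamma|\leq3rB$
such that every $g\in\Z[X_1,\ldots,X_r]$ has an expansion
\[ g(y)=\sum_{\alpha\not\geq\gamma}g_\alpha u(y)^\alpha\qquad(y\in U), \]
where the $g_\alpha\in\C_p$ do not depend on $y$, and
$v(g_\alpha u(y)^\alpha)\geq|\alpha|/4$.
\end{itemize}

Let $R:=\cO_p[[u_1,\ldots,u_r]]$. Since $J(y^0)$ is a unit, the implicit
function theorem gives $\xi\in R^n$ with $\xi(0)=y^0$, with
$\xi_k=y_k^0+u_k$ for $k\leq r$, and with $Q_i(\xi)=0$ for $i>r$. By the
uniqueness in Hensel's Lemma, $y=\xi(u(y))$ for all $y\in U$. The series $\xi$
parametrizes the formal germ of $W$ at the smooth point $y^0$. So a polynomial
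vanishes at $\xi$ exactly when it vanishes on $W_{y^0}$. Substituting $\xi$
thus embeds $\Q(W)$ in the fraction field of $R$, and turns $\partial_k$ into
$\partial/\partial u_k$. Moreover,
\[ f:=(\sigma F)(\xi)=\sum_\alpha f_\alpha u^\alpha \]
is nonzero, and it vanishes at $u(y)$ for every $y\in U$.

The series $\xi_i$, $J(\xi)$, and $\widetilde P(\xi)$ have unit constant terms,
so they are units of $R$. Hence $P(\xi)$ is a power of $p$ times a unit. Since
$p$ is a prime element of $R$, the same holds for each of the factors defining
$P$. By (\ref{eq:wr}), each $g_{k,s}$ is then an integral power of $p$ times a
unit, so its logarithmic derivative lies in $R$. Thus $\cL_k$ is a monic
operator in $\partial_k$, of order $s_k\leq B$, with coefficients in $R$, and
$\cL_kf=0$.

Consider the $R$-module generated by the $\partial^\beta f$ with $\beta_k<s_k$
for all $k$. By the equations $\cL_kf=0$ and Leibniz's Rule, it is stable under
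every $\partial_k$. So it contains all derivatives of $f$. Scale $f$ so that
the least valuation of these generators at $u=0$ is $0$. This is possible
because $f\neq0$. Then $v(\partial^\alpha f(0))\geq0$ for all $\alpha$. Since
$p\geq5$, we get
\[ v(f_\alpha)\geq-v(\alpha!)\geq-|\alpha|/4\ \text{ for all }\alpha,
\qquad v(f_\beta)\leq0\ \text{ for some $\beta$ with }|\beta|\leq rB. \]

Choose $\omega_1,\ldots,\omega_r\in(\frac12,\frac34)$ such that
$1,\omega_1,\ldots,\omega_r$ are linearly independent over $\Q$. Give a term
$au^\alpha$ the {\bf weight} $v(a)+\omega\cdot\alpha$. Let $\cT$ be the ring of
series over $\C_p$ in which the weights of the terms tend to infinity. It is
complete for the valuation given by the least weight.

The term $f_\alpha u^\alpha$ has weight at least $|\alpha|/4$, so $f\in\cT$.
The nonzero terms of $f$ have distinct weights, and one of them has weight at
most $3rB/4$. So $f$ has a unique term of least weight, and its exponent
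$\gamma$ satisfies $|\gamma|\leq3rB$. Rescale so that $f=u^\gamma-f'$. The
weights in $f'$ then exceed $\omega\cdot\gamma$ by at least some fixed
$\delta>0$.

Any $g\in\cT$ can be written as $g^\flat+u^\gamma g'$, where no term of
$g^\flat$ is divisible by $u^\gamma$. Then $g=g^\flat+fg'+f'g'$, and the least
weight in $f'g'$ exceeds that in $g$ by at least $\delta$. Repeating this with
$f'g'$ in place of $g$ gives a convergent process. It shows that $g$ is
congruent modulo $f\cT$ to a series
$\sum_{\alpha\not\geq\gamma}g_\alpha u^\alpha$ whose least weight is no smaller
than that of $g$.

For $g\in\Z[X_1,\ldots,X_r]$, the polynomial $g(\xi)$ has only nonnegative
weights. Evaluating the congruence at $u(y)$, where $f$ vanishes and
$v(u_k(y))\geq1>\omega_k+\frac14$, proves ($\star\star$).

\step{Step 5: The determinant.}
Define
\[ m:=p^{2n}(64nBM_1)^r,\qquad M:=m^r,\qquad \nu:=64nBM_1m. \]
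Note that $m=\poly(B)$. Take any $y_1,\ldots,y_M\in Y$. Let $\cD$ be the
determinant whose $b$-th row lists the values at $y_b$ of the $M$ monomials in
$X_1,\ldots,X_r$ of degree less than $m$ in each variable. We claim that
$\cD=0$. By (\ref{eq:det}),
\[ h(\cD)\leq Mm(n+B)\leq2nBMm. \]

Fix $\sigma\in G$, and let $N_\sigma$ be the number of $b$ for which
$\sigma y_b$ is good. These good points lie in at most $p^{2n}$ residue
classes. By ($\star\star$), each good row of $\sigma\cD$ is a convergent sum,
over $\alpha\not\geq\gamma$, of multiples of vectors that depend only on the
residue class and on $\alpha$. The summand indexed by $\alpha$ has entries of
valuation at least $|\alpha|/4$. The other rows have integral entries.

Expand $\sigma\cD$ by multilinearity. A term of the expansion vanishes unless
the good rows use distinct pairs (class, $\alpha$). For each class, the number
of $\alpha\not\geq\gamma$ with $|\alpha|<\nu$ is at most $|\gamma|\nu^{r-1}$,
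because such an $\alpha$ has $\alpha_k<\gamma_k$ for some $k$. So the total
number of pairs with $|\alpha|<\nu$ is at most
\[ 3nBp^{2n}\nu^{r-1}=\frac{3M}{64M_1}\leq\frac{M}{4M_1}. \]
It follows that
\[ v(\sigma\cD)\geq\frac\nu4\Big(N_\sigma-\frac M{4M_1}\Big). \]
By Step 3, the average of $N_\sigma$ over $G$ is at least $M/(2M_1)$. If
$\cD\neq0$, then (\ref{eq:norm}) gives
\[ h(\cD)\geq\frac\nu4\cdot\frac M{4M_1}\log p>4nBMm, \]
contradicting our upper bound. This proves the claim.

Our $M$ monomials are therefore linearly dependent on $Y$. By our first remark,
some nonzero polynomial in $E[X_1,\ldots,X_r]$ of degree at most $nm$ vanishes
at $x$. Its norm to $\Q$ is a nonzero polynomial in $\Q[X_1,\ldots,X_r]$, of
degree at most $nmB=\poly(B)$, that vanishes at $x$. It does not vanish on $W$,
since $X_1,\ldots,X_r$ are algebraically independent there. This contradicts
the genericity of $x$. \qed

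\end{document}
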